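# On Fourier Transforms of Relative Invariants over $p$-adic Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the fundamental theorem of prehomogeneous vector spaces over $p$-adic fields for all reductive prehomogeneous vector spaces, with no regularity assumption and no condition on the orbits. We deduce it from a result on arbitrary representations of semisimple groups: the Fourier transform of a function of the invariants is a weak limit of linear combinations of integrals over closed orbits.

## 1 Introduction

The fundamental theorem of prehomogeneous vector spaces computes the Fourier transform of a complex power of a relative invariant. M. Sato proved it for regular spaces over archimedean fields (see [Ki03]). Igusa [Ig84] and F. Sato [Sa89] obtained $p$-adic versions for regular spaces, under finiteness conditions on the singular orbits. Li [Li19, §1.2] notes that the non-archimedean functional equation is known only under additional assumptions.

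Over other fields regularity is not needed. Let $G$ be a connected reductive group acting on $V$ with an open orbit, and let $f$ be a relatively invariant polynomial. The dual space $V^\vee$ carries a relatively invariant polynomial $f^\vee$ with the inverse character. The set $\{f^\vee\neq0\}$ contains a unique closed orbit $O_f^\vee$, which is the image of $\operatorname{grad}\log f$. If $V$ is not regular, this orbit has positive codimension. We write $dy$ for its invariant measure.

**Theorem 1.1 (Gyoja [Gy91]).** *Over $\mathbb R$, the Fourier transform of $|f|^s$ is a linear combination, with coefficients meromorphic in $s$, of the distributions $|f^\vee|^{-s}dy$ on the connected components of $O_f^\vee(\mathbb R)$.*

Denef and Gyoja [DG98] proved the analogue over finite fields of large characteristic. Cluckers and Herremans [CH07] treated regular spaces modulo powers of large primes. We know of no general result for non-regular spaces over a $p$-adic field. In this paper we prove one.

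Let $F$ be a finite extension of $\mathbb Q_p$, and let $(G,V)$ be a reductive prehomogeneous vector space over $F$. Let $P_1,\dots,P_r$ represent the absolutely irreducible relative invariants up to scalars and Galois conjugation. We take $P_i$ with coefficients in the field of definition $F_i$ of its zero set. Set $P=(P_1,\dots,P_r)$ and $P^\vee=(P_1^\vee,\dots,P_r^\vee)$. Let $O^\vee=O_f^\vee$ for $f=\prod_i N_{F_i/F}P_i$, and let $O_1,\dots,O_\nu$ be the $G(F)$-orbits in $O^\vee(F)$.

**Theorem 1.2.** *There are rational functions $\gamma_1,\dots,\gamma_\nu$ of the quasi-character $\omega$ of $\prod_iF_i^\times$ such that*
$$\int_{V(F)}\widehat\Psi(x)\,\omega(P(x))\,dx=\sum_{j=1}^\nu\gamma_j(\omega)\int_{O_j}\Psi(y)\,\omega(P^\vee(y))^{-1}dy$$
*for every Schwartz–Bruhat function $\Psi$ on $V^\vee(F)$, both sides being continued rationally in $\omega$.*

There is no restriction on $p$, and $G$ may have infinitely many orbits. The theorem concerns the full family of quasi-characters and the integral over all of $V(F)$; see Remark 4.5 for its precise scope.

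The classical $p$-adic proofs rest on the uniqueness of equivariant distributions. For non-regular spaces this uniqueness can fail for every $\omega$ (Example 4.6). We use instead the following result, in which no open orbit is required.

**Theorem 1.3.** *Let $V$ be a representation of a connected semisimple $F$-group $G$, with quotient map $\pi:V\to V/\!/G$. Let $0\ne\Delta\in F[V^\vee]^G$. Let $\Psi$ be a Schwartz–Bruhat function on $V^\vee(F)$ whose integral over $G(F)y$ vanishes for every $y\in V^\vee(F)$ with closed orbit and $\Delta(y)\ne0$. Then $\pi_*(\widehat\Psi\,dx)=0$.*

The closest earlier results are those of Waldspurger [Wa97] for Lie algebras and of Kazhdan and Polishchuk [KP03] for "nice" representations. They concern stable distributions when the generic stabilizer is reductive. From them we take the idea of proving a local statement by Poisson summation, with auxiliary test functions at other places.

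In our situation the generic orbits need not be closed, and the sum over orbits on the dual side may diverge. We handle this by a second Poisson summation, along Luna's slices. The homotopy argument applied to these slices goes back to Ono [On68]. To return from rational points to the Haar measure of $V(F)$, we prove the following estimate for an arbitrary representation.

**Proposition 1.4.** *Let $G$ be a connected reductive group without nontrivial $K$-characters over a number field $K$. Let $V$ be a representation, and put $n=\dim_{\mathbb Q}V(K)$. There is a $G(K)$-stable thin set $\Sigma\subset V(K)$ such that, for every $\varphi\in C_c(V(\mathbb A))$, the function*
$$g\longmapsto\sup_{t\ge1}\ t^{-n}\sum_{x\in V(K)\setminus\Sigma}|\varphi(t^{-1}gx)|$$
*is integrable on $G(\mathbb A)/G(K)$. Here $t$ acts at the archimedean places.*

Estimates of theta series by weights on Siegel sets go back to Weil [We65]. For prehomogeneous spaces, convergence was studied by H. Saito [Sai03] and by Finis and Lapid [FL24], whose special subspaces are close to the boundary case of Lemma 3.5. Discarding special points to control the cusp is familiar from the work of Bhargava [Bh05].

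## 2 Preliminary Notions and Results

We collect here the known results used below. An orbit is called closed if it is Zariski closed over an algebraic closure. The stabilizer of such an orbit under a reductive group is reductive.

### 2.1 Fourier Transforms

Let $\psi$ be a nontrivial additive character of a local field, or of $\mathbb A/K$. For a Schwartz–Bruhat function $\Psi\in\mathcal S(V^\vee)$ we set
$$\widehat\Psi(x)=\int\Psi(\xi)\,\psi(\langle x,\xi\rangle)\,d\xi,\qquad (g\Psi)(\xi)=\Psi(g^{-1}\xi).$$
For a lattice $\Lambda$ over a $p$-adic field, $\Lambda^\perp$ denotes its annihilator under $\psi(\langle\,,\rangle)$.

We need two facts over $F$ (see [PR94, Chapter 6]). The $F$-points of a homogeneous space form finitely many orbits, all open. Moreover $H^1(F,S)=1$ for every simply connected semisimple group $S$ (Kneser's theorem).

### 2.2 Prehomogeneous Vector Spaces

For this subsection see [Gy91, §1] and [Ki03, Chapter 2]. We keep the notation of Theorem 1.2. The Galois conjugates of the $P_i$ are algebraically independent, their characters are independent, and every relative invariant is a constant times a monomial in them. The same holds for the $P_i^\vee$.

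Put $T=\prod_iF_i^\times$. Then $P(gx)=\chi(g)P(x)$ and $P^\vee(g\xi)=\chi(g)^{-1}P^\vee(\xi)$ for a homomorphism $\chi:G(F)\to T$, whose image is open and of finite index. Put $\Omega^\vee=\{\prod_iN_{F_i/F}P_i^\vee\ne0\}$, so that $O^\vee$ is closed in $\Omega^\vee$.

Fix uniformizers $\varpi_i\in F_i$, and let $q_i$ be the order of the residue field. We write $\omega=\prod_i\eta_i|\cdot|^{s_i}$ with $\eta_i(\varpi_i)=1$. A function of $\omega$ is *rational* if it is rational in the $q_i^{-s_i}$ for each $\eta=(\eta_i)$. Set
$$Z(\Phi,\omega)=\int_{V(F)}\Phi\,\omega(P)\,dx,\qquad Z_j^\vee(\Psi,\omega)=\int_{O_j}\Psi\,\omega(P^\vee)^{-1}dy .$$

The first integral converges when all $\operatorname{Re}s_i\ge0$. For the second, note that $dy=|\alpha|^{1/2}$ for an invariant section $\alpha$ of the square of the canonical bundle of $O^\vee$. On a resolution of the closure of $O^\vee$, it has poles only above the complement of $\Omega^\vee$. So $Z_j^\vee$ converges when all $\operatorname{Re}s_i\ll0$.

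The sets $O_j$ are semi-algebraic. Hence both integrals are finite linear combinations of integrals of products of powers of absolute values over bounded semi-algebraic sets. Such integrals are rational by Denef's theorem [De84, De85].

### 2.3 Adelic Groups

Let $K$ be a number field of degree $d$. Let $G$ be a connected reductive $K$-group without nontrivial $K$-characters. Then $[G]=G(\mathbb A)/G(K)$ has finite volume.

Fix a maximal $K$-split torus $A$ and a system of positive roots. Let $\mathfrak a^+\subset X_*(A)\otimes\mathbb R$ be the closed dominant chamber, and let $2\rho$ be the sum of the positive roots with multiplicities. For $\lambda\in X_*(A)\otimes\mathbb R$, let $e^\lambda\in A(K_\infty)$ be the element on which a character $\mu$ takes the value $e^{\mu(\lambda)}$ at every archimedean place.

**(A1)** (Reduction theory; see [MW95, I.2].) There is a compact set $\mathcal K\subset G(\mathbb A)$ such that, for all measurable $\phi\ge0$ on $[G]$,
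$$\int_{[G]}\phi\ \ll\ \int_{\mathfrak a^+}\sup_{c\in\mathcal K}\phi(ce^{-\lambda})\,e^{-2d\rho(\lambda)}d\lambda .$$

**(A2)** Let $O$ be a closed orbit in a representation of $G$. Only finitely many $G(K)$-orbits in $O(K)$ have a $G(\mathbb A)$-orbit meeting a given compact set. This follows from the finiteness of the class number [Bo63] and from [BH62, Theorem 6.9].

**(A3)** If $y\in O(K)$ and $H=G_y^0$, the map $G(\mathbb A)/H(\mathbb A)\to O(\mathbb A)$ is proper. Indeed, by Lang's theorem its source is open and closed in $(G/H)(\mathbb A)$, and $G/H\to O$ is finite.

**(A4)** Call a morphism $p:\mathcal V\to V$ from a geometrically irreducible $K$-variety *thin* if it is not dominant, or is generically finite of degree greater than one. Then $p(\mathcal V(K_w))$ fails to be dense in $V(K_w)$ for infinitely many finite places $w$ (see [Se92, §3.5]).

## 3 Some Auxiliary Results on Generic Orbits and Theta Series

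Let $G$ be a connected semisimple group over a number field $K$, and let $V$ be a representation. We write $\pi:V\to B$ and $\pi^\vee:V^\vee\to B^\vee$ for the quotient maps.

Over $\overline K$, the dual of a representation of a connected reductive group is its twist by a Chevalley involution. So $\dim B=\dim B^\vee$. Since $G$ has no characters, every rational invariant is a quotient of polynomial invariants. By Rosenlicht's theorem, the maximal dimension of an orbit in $V$ or $V^\vee$ is therefore $\dim V-\dim B$.

**Lemma 3.1.** *There is a nonzero $\Delta_0\in K[V^\vee]^G$, which can be taken divisible by any given nonzero invariant, with the following properties. Put $X=\{\Delta_0\ne0\}$, and let $Y\subset X$ be the set of points with closed orbit.*

*(i) $Y$ is a smooth closed subvariety of $X$. There is a $G$-stable subbundle $N\subset Y\times V^\vee$, defined over $K$, with $\ker d\pi^\vee_y=\mathfrak gy\oplus N_y$. The map $(y,n)\mapsto y+n$ is an isomorphism $N\to X$.*

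*(ii) For $y\in Y$, the group $H_y:=G_y^0$ has an open orbit $M_y^0$ in the dual space $M_y$ of $N_y$. Its complement has codimension at least two.*

*Proof.* Choose $\Delta_0$ so that $X$ lies over the principal stratum of $B^\vee$. By Luna's slice theorem [Lu73], $\pi^\vee$ is smooth on $X$, the set $Y$ is smooth, closed and equidimensional, and its orbits have constant dimension. Moreover, for any $G_y$-stable complement $N_y$ of $\mathfrak gy$ in $\ker d\pi_y^\vee$, the map
$$G\times^{G_y}N_y\longrightarrow(\pi^\vee)^{-1}(\pi^\vee(y)),\qquad[g,n]\longmapsto g(y+n)\tag{3.1}$$
is an isomorphism.

As $Y$ is affine and $G$ is reductive, the inclusion of the bundle $(\mathfrak gy)_y$ in $(\ker d\pi^\vee_y)_y$ splits equivariantly over $K$. This gives $N$. The map $N\to X$ is bijective by (3.1), so it is an isomorphism by Zariski's main theorem.

Consider the closed set of points of $V^\vee$ whose orbit has less than maximal dimension. The union of its components of codimension one is the zero set of an invariant, because $G$ has no characters. The other components meet a general fibre of $\pi^\vee$ in codimension at least two. After shrinking $X$, each fibre (3.1) thus contains an open orbit whose complement has codimension at least two. The same then holds for $H_y$ acting on $N_y$, and, by the Chevalley involution, on $M_y$. ∎

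We denote by $\tau:X\to Y$ the projection $y+n\mapsto y$. In particular, $Y=\tau(X)$ is geometrically irreducible.

**Lemma 3.2.** *Let $y\in Y(K)$. Then $M_y^0$ is geometrically simply connected, and its only units are the constants. For each finite place $v$, the group $H_y(K_v)$ acts transitively on $M_y^0(K_v)$.*

*Proof.* The complement of $M_y^0(\mathbb C)$ has real codimension at least four. Hence the units are constant, and $\pi_1(M_y^0(\mathbb C))=\pi_2(M_y^0(\mathbb C))=0$.

Let $\widetilde H$ be the simply connected cover of the derived group of $H_y$. It acts transitively on $M_y^0$. Otherwise $M_y^0$ would map onto a nontrivial quotient torus of $H_y$ and would have nonconstant units.

Let $S\subset\widetilde H$ be the stabilizer of a rational point. By the homotopy sequence, $S(\mathbb C)$ is connected and simply connected. So $S$ is an extension of a simply connected semisimple group by a unipotent group. Kneser's theorem gives $H^1(K_v,S)=1$, which proves transitivity. ∎

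Let $V^{\rm reg}\subset V$ be the dense open set where $\mathfrak gx$ has codimension $\dim B$ and $d\pi_x$ has rank $\dim B$. For such $x$, the annihilator $(\mathfrak gx)^\perp$ consists of the differentials at $x$ of the invariants. Set
$$C=\{(y,x)\in Y\times V:\langle x,\mathfrak gy\rangle=0\},$$
$$C^0=\{(y,x)\in C: x\in V^{\rm reg},\ x|_{N_y}\in M_y^0\}.$$
Then $C$ is a vector bundle over $Y$, and $C^0$ is open in it.

**Lemma 3.3.** *For every finite place $w$ and every nonempty open set $U\subset V(K_w)$, there is $(y,x)\in C^0(K_w)$ with $x\in U$.*

*Proof.* We first show that $C\to V$ is dominant. Over $\mathbb C$, take a Hermitian product $(\,,)$ on $V^\vee$ invariant under a maximal compact subgroup. Let $y\in Y$ have minimal norm in its orbit, as in [KN79], and put $x=(\,\cdot\,,y)\in V$. Minimality gives $(y,x)\in C$.

Since $\mathfrak g$ is stable under adjoints, $\mathfrak gx=\{(\,\cdot\,,\eta):\eta\in\mathfrak gy\}$. Thus $\mathfrak gx+(\mathfrak gy)^\perp=V$. Both summands lie in the image of the differential of $C\to V$, which proves dominance.

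The restriction $(\mathfrak gy)^\perp\to M_y$ is surjective. So each of the two conditions defining $C^0$ holds on a nonempty open subset of the irreducible variety $C$. Hence $C^0$ is nonempty, of dimension $\dim V+\dim B$. It lies in the vector bundle over $V^{\rm reg}$ with fibres $(\mathfrak gx)^\perp$, which has the same dimension. So it is dense and open in that bundle. The $K_w$-points of the bundle above $U$ are Zariski dense, and the lemma follows. ∎

From here to the end of the proof of Proposition 3.6, $G$ may be any group as in §2.3. For $\lambda\in\mathfrak a^+$ and $k\ge0$, let $V(\lambda,k)$ be the sum of the weight spaces $V_\mu$ of $A$ with $\mu(\lambda)\ge-k$. It is stable under the parabolic subgroup $Q_\lambda$ with Lie algebra $\bigoplus_{\alpha(\lambda)\ge0}\mathfrak g_\alpha$. We obtain finitely many proper morphisms
$$p_{\lambda,k}:G\times^{Q_\lambda}V(\lambda,k)\longrightarrow V .$$

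**Definition 3.4.** Let $\Sigma=\Sigma(G,V)$ be the union of the sets $G(K)\cdot V(\lambda,k)(K)$ for which $p_{\lambda,k}$ is thin. Let $\mathcal D$ be the set of $(\lambda,k)$ with $V(\lambda,k)(K)\not\subset\Sigma$. Counting weights with multiplicity, put
$$E(\lambda,k)=2\rho(\lambda)-\sum_\mu\max\{0,-\mu(\lambda)-k\}.$$

**Lemma 3.5.** *There is $\varepsilon>0$ such that $E(\lambda,k)\ge\varepsilon\|\lambda\|$ on $\mathcal D$.*

*Proof.* The set $\mathcal D$ is a finite union of closed rational polyhedral cones, on each of which $E$ is linear. Also $E(0,k)=0$. By considering generators of these cones, it suffices to prove $E(\lambda,k)>0$ when $(\lambda,k)\in\mathcal D$ is integral and $\lambda\ne0$.

Such a $\lambda$ is not central, since $G$ has no $K$-characters. So $2\rho(\lambda)>0$. We grade $\mathfrak g$ and $V$ by $\lambda$ and write $p=p_{\lambda,k}$.

The map $p$ is not thin, hence it is dominant. So $\mathfrak gx+V_{\ge-k}=V$ for general $x\in V_{\ge-k}$. For each integer $j\le0$ we have $\mathfrak g_{\ge j}x\subset V_{\ge j-k}$, and therefore
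$$\dim V_{<j-k}\le\dim\mathfrak g_{<j}.\tag{3.2}$$
Summing over $j\le0$ gives $E(\lambda,k)\ge0$.

Suppose that $E(\lambda,k)=0$. Then (3.2) is always an equality. The case $j=0$ shows that $p$ is generically finite. As it is not thin, it is birational.

The Jacobian of $p$ at $[1,x]$ is the determinant of the map $\mathfrak g_{<0}\to V/V_{\ge-k}$ given by the action on $x$. This map is block triangular. Its diagonal blocks $\mathfrak g_j\to V_{j-k}$ are square and depend only on the component of $x$ in $V_{-k}$. Hence $p$ is étale at $[1,x]$ for some $x\in V_{-k}$. By Zariski's main theorem, $p^{-1}$ is regular at $x$, with value $[1,x]$.

Put $e=\dim\mathfrak g_{>0}$, and consider the rational map
$$V\dashrightarrow G\times^{Q_\lambda}V_{\ge-k}\longrightarrow G/Q_\lambda\longrightarrow\mathbb P({\textstyle\bigwedge^e}\mathfrak g),$$
where the last arrow sends the base point to $\bigwedge^e\mathfrak g_{>0}$. Represent it by a polynomial map $c:V\to\bigwedge^e\mathfrak g$ over $K$ with coprime coordinates. Such a $c$ is unique up to a scalar. So it is homogeneous, and it is equivariant up to a $K$-character of $G$, hence equivariant.

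The map $c$ does not vanish where the rational map is regular. Thus $c(x)$ is a nonzero vector of weight $2\rho(\lambda)>0$. But $x$ has weight $-k$, so $c(x)$ has weight $-k\deg c\le0$. This is a contradiction. ∎

**Proposition 3.6.** *Proposition 1.4 holds with the set $\Sigma$ of Definition 3.4.*

*Proof.* Suppose that $\varphi(t^{-1}ce^{-\lambda}x)\ne0$ with $c\in\mathcal K$ and $x\in V(K)$. Then the weight components $x_\mu$ lie in fixed lattices, and $\|x_\mu\|\ll te^{\mu(\lambda)}$. Put $k=\log t+k_0$ for a large constant $k_0\geq 0$. Then $x_\mu=0$ whenever $\mu(\lambda)<-k$.

So points outside $\Sigma$ occur only if $(\lambda,k)\in\mathcal D$. The determinant of $V$ is a $K$-character, so $\sum_\mu\mu=0$. The number of points is therefore
$$\ll\prod_{\mu(\lambda)\ge-k}e^{d(\mu(\lambda)+k)}=e^{nk}\,e^{2d\rho(\lambda)-dE(\lambda,k)}\ll t^n\,e^{2d\rho(\lambda)}e^{-d\varepsilon\|\lambda\|}.$$
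The assertion follows from (A1). ∎

Consequently
$$\Theta_{G,V}(\varphi)=\int_{[G]}\sum_{x\in V(K)\setminus\Sigma}\varphi(gx)\,dg$$
is a $G(\mathbb A)$-invariant positive Radon measure on $V(\mathbb A)$, of polynomial growth in the archimedean variable. It converges absolutely on $\mathcal S(V(\mathbb A))$. For fixed finite part, it is a tempered distribution in $\varphi_\infty$.

We return to a semisimple $G$. For an open set $U\subset V(K_w)$, let $Y_U$ be the set of $y\in Y(K_w)$ such that $(y,x)\in C^0$ for some $x\in U$. It is open, and it is $G(K_w)$-stable if $U$ is.

**Lemma 3.7.** *Let $W$ be a nonempty finite set of finite places. Let $U_w\subset V(K_w)$, for $w\in W$, be open sets such that no point of $\Sigma$ lies in all of them. If $y\in Y(K)$ lies in every $Y_{U_w}$, then $H_y$ has no nontrivial $K$-character. Moreover $M_y^0(K)\cap\Sigma(H_y,M_y)=\emptyset$.*

*Proof.* By weak approximation in $(\mathfrak gy)^\perp$, there is $x\in V(K)\setminus\Sigma$ with $(y,x)\in C^0$. The kernel of $(\mathfrak gy)^\perp\to M_y$ consists of differentials of invariants, so the reductive group $H_y$ acts trivially on it. Hence the stabilizer $S$ of $x$ in $H_y$ equals that of $x|_{N_y}\in M_y^0$. By (3.1),
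$$\dim S=\dim H_y-\dim N_y=\dim G-(\dim V-\dim B)=\dim G_x .$$
Thus $S^0=G_x^0$.

We claim that $S^0$ has no nontrivial $K$-character. Let $S^1\subset S^0(\mathbb A)$ be the common kernel of the absolute values of its $K$-characters. It is unimodular and contains $S^0(K)$. Take $0\le\varphi\in C_c(V(\mathbb A))$ with $\varphi(x)>0$. Unfolding the contribution of $G(K)x$ to $\Theta_{G,V}(\varphi)$ gives
$$0<\int_{G(\mathbb A)/S^1}\varphi(gx)\,dg<\infty .$$

Suppose that $h\in S^0(\mathbb A)\setminus S^1$. The group $h^{\mathbb Z}$ acts freely and properly on the right of $G(\mathbb A)/S^1$. The element $h$ preserves the integrand and multiplies the measure by some $\beta>0$. The integral is then a positive multiple of $\sum_{i\in\mathbb Z}\beta^i=\infty$. This proves the claim.

Hence every $K$-character of $H_y$ has a power which is trivial on $S$. That power defines a unit on $M_y^0$, so it is trivial by Lemma 3.2. As $H_y$ is connected, the character itself is trivial.

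Finally, consider a map $p_{\lambda,k}$ for $(H_y,M_y)$. If it is not dominant, its image misses $M_y^0$. If it is dominant and generically finite, equivariance makes it a connected finite étale covering over $M_y^0$. Its degree is then one by Lemma 3.2, so it is not thin. ∎

**Lemma 3.8.** *Let $w$ be a finite place, and let $U\subset V(K_w)$ be a nonempty open set stable under $K_w^\times$. There is $\Psi_w\in\mathcal S(V^\vee(K_w))$ such that:*

*(i) $\operatorname{supp}\widehat\Psi_w\subset U$;*

*(ii) $\operatorname{supp}\Psi_w\subset X(K_w)$ and $\tau(\operatorname{supp}\Psi_w)\subset Y_U$;*

*(iii) for every $y\in Y(K_w)$, the Fourier transform of $n\mapsto\Psi_w(y+n)$ on $N_y(K_w)$ is supported in $M_y^0(K_w)$;*

*(iv) $\int\widehat\Psi_w(x)\,\psi(-I_w(x))\,dx\ne0$ for some $I_w\in K_w[V]^G$.*

*Proof.* By Lemma 3.3, choose $(y_0,x_0)\in C^0(K_w)$ with $x_0\in U$. Fix a lattice $\Lambda\subset V^\vee(K_w)$. For $a,b\in K_w^\times$ put
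$$\Psi_w(\xi)=\mathbf 1_{y_0+a\Lambda}(\xi)\,\psi\big(-\langle x_0,\xi\rangle/ab\big).$$
Then
$$\widehat\Psi_w\big((x_0+z)/ab\big)=\operatorname{vol}(a\Lambda)\,\mathbf 1_{b\Lambda^\perp}(z)\,\psi\big(\langle z,y_0\rangle/ab\big).\tag{3.3}$$
So (i) holds for small $b$, and (ii) holds for small $a$.

The function in (iii) is zero unless $y\in\tau(y_0+a\Lambda)$. In that case it is a character times a multiple of the characteristic function of a coset of $N_y\cap a\Lambda$. Its Fourier transform is then supported in $(ab)^{-1}(x_0+b\Lambda^\perp)|_{N_y}$. The condition $x|_{N_y}\in M_y^0$ is open in $(y,x)\in Y\times V$, is stable under scaling $x$, and holds at $(y_0,x_0)$. So (iii) holds for small $a$ and $b$.

Since $x_0\in V^{\rm reg}$ and $y_0\in(\mathfrak gx_0)^\perp$, there is an invariant $I$ over $K_w$ with $dI(x_0)=y_0$. For $z\in b\Lambda^\perp$ we have
$$I(x_0+z)-I(x_0)-\langle z,y_0\rangle=O(|b|^2).$$
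Take $|b/a|$ small and put $I_w(x)=I(abx)/ab$. By (3.3), the integrand in (iv) is a nonzero constant on its support. ∎

## 4 Main Theorems

We begin with Theorem 1.3.

**Theorem 4.1.** *Let $G$, $V$, $\Delta$ and $\Psi$ be as in Theorem 1.3. Then*
$$\int_{V(F)}\widehat\Psi(x)\,h(\pi(x))\,dx=0$$
*for every locally constant function $h$ on $(V/\!/G)(F)$. Equivalently, $\pi_*(\widehat\Psi\,dx)=0$.*

*Proof.* **Step 1: passage to a number field.** We may replace $G$ by its image in $GL(V)$, whose rational orbits are finite unions of the old ones.

The $GL(V)$-orbit of $\mathfrak g$ in the Grassmannian of $\mathfrak{gl}(V)$ is a smooth variety. It is defined over $\mathbb Q$, because semisimple Lie algebras and their representations have split $\mathbb Q$-forms. By the implicit function theorem, its points over $\overline{\mathbb Q}\cap F$ are dense in its $F$-points. The $GL(V)(F)$-orbits are open. So, after a change of basis, $G$ is defined over a number field $K\subset F$. We enlarge $K$ so that $K_v=F$ for the induced place $v$.

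Fix a nontrivial character $\psi$ of $\mathbb A/K$. After rescaling $V^\vee(F)$, we may assume that its component at $v$ is the given one.

Write $\Delta=\sum a_i\Delta_i$, with $0\ne\Delta_i\in K[V^\vee]^G$ and with $a_i\in F$ linearly independent over $K$. In Lemma 3.1 take $\Delta_0$ divisible by $\Delta_1$. Then $\Delta$ has no zero on $X(K)$, and the hypothesis gives
$$\int_{G(F)/H_y(F)}\Psi(gy)\,dg=0\qquad\text{for all }y\in Y(K).\tag{4.1}$$

**Step 2: the test function.** By (A4), we may assign distinct finite places $w\ne v$ to the thin maps $p_{\lambda,k}$, so that the image of the $K_w$-points is not dense. Let $U_w$ be the complement of the closure of that image. If there is no thin map, take one finite place $w\ne v$ and $U_w=V(K_w)$. Let $W$ be the set of chosen places. Each $U_w$ is stable under $G(K_w)$ and $K_w^\times$, and no point of $\Sigma$ lies in all the $U_w$.

Define $\Psi_{\mathbb A}=\Psi_\infty\otimes\bigotimes_{u<\infty}\Psi_u$ as follows. Put $\Psi_v=\Psi$. For $w\in W$, take $\Psi_w$ from Lemma 3.8. At the other finite places, take the characteristic function of the integral points. The Schwartz function $\Psi_\infty$ is arbitrary for now.

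Put $\Phi=\widehat\Psi_{\mathbb A}$ and $\Theta=\Theta_{G,V}$. By Lemma 3.8(i), $\Phi$ vanishes on $G(\mathbb A)\Sigma$. Poisson summation therefore gives
$$\Theta(\Phi)=\int_{[G]}\sum_{x\in V(K)}\Phi(gx)\,dg=\int_{[G]}\sum_{\xi\in V^\vee(K)}\Psi_{\mathbb A}(g\xi)\,dg.\tag{4.2}$$

**Step 3: $\Theta(\Phi)=0$ if $\Psi_\infty$ has compact support.** By Lemma 3.8(ii), only $\xi\in X(K)$ contribute to (4.2). For $y\in Y(K)$ put
$$\Psi_{y,g}(n)=\Psi_{\mathbb A}(g(y+n))\quad(n\in N_y(\mathbb A)),\qquad\vartheta_y(g)=\sum_{n\in N_y(K)}\Psi_{y,g}(n).$$
By Lemma 3.1, the last integrand in (4.2) is $\sum_y\vartheta_y(g)$. We also have $\vartheta_{\gamma y}(g)=\vartheta_y(g\gamma)$ for $\gamma\in G(K)$.

The values $\pi^\vee(y)$ which occur are rational points of the compact set $\pi^\vee(\operatorname{supp}\Psi_{\mathbb A})$. So they are finite in number. The corresponding fibres are closed in $V^\vee$ and contained in $X$. Applying $\tau$ on them, we find a compact set which contains $gy$ whenever $\Psi_{y,g}\ne0$.

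By (A2), only finitely many $G(K)$-orbits of points $y$ occur. Since $H_y(K)$ has finite index in $G_y(K)$, it suffices to show that each
$$J_y=\int_{G(\mathbb A)/H_y(K)}\vartheta_y(g)\,dg$$
converges absolutely and is zero.

Fix a contributing $y$, and write $H=H_y$ and $M=M_y$. By Lemma 3.8(ii), $y$ lies in every $Y_{U_w}$. By Lemma 3.7, $H$ has no nontrivial $K$-character. In particular it acts on $N_y$ with determinant one. Poisson summation on $N_y$, together with Lemma 3.8(iii), gives
$$\vartheta_y(g\sigma)=\sum_{m\in M^0(K)}\widehat\Psi_{y,g}(\sigma m)\qquad(\sigma\in H(\mathbb A)).$$

By Lemma 3.7 and Proposition 3.6 for $(H,M)$, the formula
$$\Theta_M(\varphi)=\int_{[H]}\sum_{m\in M^0(K)}\varphi(\sigma m)\,d\sigma$$
defines a positive Radon measure of polynomial growth on $M(\mathbb A)$. Hence $g\mapsto\Theta_M(|\widehat\Psi_{y,g}|)$ is locally bounded. By (A3) it has compact support modulo $H(\mathbb A)$. So $J_y$ converges absolutely, and
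$$J_y=\int_{G(\mathbb A)/H(\mathbb A)}\Theta_M(\widehat\Psi_{y,g})\,dg.\tag{4.3}$$

Fix a continuous function $\varphi^v\ge0$ at the places other than $v$, compactly supported at the finite places and rapidly decreasing at infinity. Then $\varphi_v\mapsto\Theta_M(\varphi_v\otimes\varphi^v)$ is an $H(F)$-invariant Radon measure on $M(F)$, concentrated on $M^0(F)$. By Lemma 3.2 this set is a single orbit. So the measure is a multiple of the Haar measure of $M(F)$. By linearity,
$$\Theta_M(\varphi_v\otimes\varphi^v)=\Theta'(\varphi^v)\int_{M(F)}\varphi_v$$
for a functional $\Theta'$.

By Fourier inversion, the integral of the $v$-component of $\widehat\Psi_{y,g}$ is a constant times $\Psi(g_vy)$. Thus (4.3) contains the integral (4.1) as a factor, and $J_y=0$.

**Step 4: separation of the fibres.** The number $\Theta(\Phi)$ is a tempered distribution in $\Phi_\infty$. By Step 3 it vanishes on a dense subspace of the Schwartz space, so it vanishes for every $\Phi_\infty$. From now on we take $\Phi_\infty\in C_c^\infty(V(K_\infty))$.

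Write $\Theta(\Phi)=\sum_{b\in B(K)}\Theta_b(\Phi)$, where $\Theta_b$ is the contribution of the points with $\pi(x)=b$. Embed $B$ in an affine space. The $b$ which occur lie in a lattice depending only on the finite part of $\Phi$. Multiply $\Phi_\infty$ by $\beta\circ\pi$, where $\beta$ is a smooth function equal to $1$ at $b$ and to $0$ at the other lattice points. This shows that
$$\Theta_b(\Phi)=0\qquad\text{for every }b .$$

Now put
$$\Phi'(x)=\Phi(x)\,h(\pi(x_v))\prod_{w\in W}\psi_w(-I_w(x_w)).$$
For $x\in V(K)$, the new factor is constant on $G(\mathbb A)x$, and its value depends only on $\pi(x)$. Hence $\Theta(\Phi')=0$.

**Step 5: dilation.** Choose $\Phi_\infty$ with nonzero integral, and apply Step 4 to its dilates. With $n=\dim_{\mathbb Q}V(K)$, we get
$$\int_{[G]}t^{-n}\sum_{x\in V(K)}\Phi'(t^{-1}gx)\,dg=0\qquad(t\ge1).$$
For fixed $g$ the integrand is a Riemann sum. As $t\to\infty$ it tends to $\int_{V(\mathbb A)}\Phi'$, for the measure giving $V(\mathbb A)/V(K)$ volume one. Points of $\Sigma$ do not contribute, so Proposition 3.6 allows dominated convergence. Therefore $\int_{V(\mathbb A)}\Phi'=0$.

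This integral is a product of local integrals, almost all equal to one. Those at $W$ are nonzero by Lemma 3.8(iv). Those at the remaining places other than $v$ are nonzero by construction. So the factor at $v$ vanishes, as asserted. ∎

The theorem implies the vanishing of exponential sums, at every prime and for every modulus.

**Corollary 4.2.** *Let $G$ be connected semisimple over $F$. Let $\Lambda\subset V(F)$ be a lattice, and let $h$ be locally constant. Then*
$$\int_\Lambda h(\pi(x))\,\psi(\langle x,\xi\rangle)\,dx=0$$
*unless $\xi+\Lambda^\perp$ contains a point with closed orbit.*

*Proof.* Apply Theorem 4.1 to the characteristic function of $\xi+\Lambda^\perp$. ∎

We now prove Theorem 1.2, in the notation of §2.2.

**Theorem 4.3.** *Let $(G,V)$ be a reductive prehomogeneous vector space over $F$. There are rational functions $\gamma_j$, regular where all $\operatorname{Re}s_i>0$, such that*
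$$Z(\widehat\Psi,\omega)=\sum_{j=1}^\nu\gamma_j(\omega)\,Z_j^\vee(\Psi,\omega)\qquad\text{for all }\Psi\in\mathcal S(V^\vee(F)).$$

*Proof.* Put $L_\omega(\Psi)=Z(\widehat\Psi,\omega)$. A change of variables gives
$$L_\omega(g\Psi)=\omega(\chi(g))L_\omega(\Psi),\qquad Z_j^\vee(g\Psi,\omega)=\omega(\chi(g))Z_j^\vee(\Psi,\omega).\tag{4.4}$$
The map $P^\vee:O_j\to T$ is a submersion. Let $m_j\Psi$ be the density of the direct image of $\Psi\,dy$ with respect to a Haar measure of $T$. Then $Z_j^\vee(\Psi,\omega)=\int_T(m_j\Psi)\,\omega^{-1}$. We first show that
$$m_1\Psi=\dots=m_\nu\Psi=0\quad\Longrightarrow\quad L_\omega(\Psi)=0.\tag{4.5}$$

Let $D$ be the derived group of $G$. Over $\overline F$, its invariants are spanned by the relative invariants of $G$. So $P$ and $P^\vee$ are the quotient maps for $D$.

The $D$-orbits in $O^\vee$ all have the same dimension. They are therefore closed in $\Omega^\vee$, and hence in $V^\vee$. Since $G$ is transitive on the torus $P^\vee(\Omega^\vee)$, the orbit $O^\vee$ meets every fibre of $P^\vee$ in $\Omega^\vee$. Each fibre contains exactly one closed $D$-orbit. Thus the closed $D$-orbits in $\Omega^\vee$ are exactly the fibres of $P^\vee|_{O^\vee}$.

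Put $G_1=\ker(\chi:G(F)\to T)$. A nonempty fibre of $O_j\to T$ is one $G_1$-orbit, and it is a finite union of $D(F)$-orbits. The stabilizer of $D(F)y$ in $G_1$ is $D(F)G_y(F)$. It depends only on the orbit $O_j$ containing $y$, since $G(F)/D(F)$ is abelian. So $G_1$ permutes the $D(F)$-orbits in $O^\vee(F)$ through a finite quotient.

Let $\Gamma\subset G_1$ be a set of representatives for this quotient, and put $\Psi'=\sum_{g\in\Gamma}g\Psi$. For $y\in O_j$, the integral of $\Psi'$ over $D(F)y$ is a multiple of $m_j\Psi(P^\vee(y))$. If all $m_j\Psi$ vanish, Theorem 4.1 for $D$ gives $P_*(\widehat{\Psi'}dx)=0$. Hence $L_\omega(\Psi')=0$. By (4.4), $L_\omega(\Psi')=|\Gamma|\,L_\omega(\Psi)$. This proves (4.5).

Assume now that all $\operatorname{Re}s_i>0$. By (4.5), the restriction of $L_\omega$ to $\Omega^\vee(F)$ is supported on $O^\vee(F)$. On each $O_j$, a distribution with the equivariance (4.4) is unique up to a scalar. So there are numbers $\gamma_j(\omega)$ such that
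$$L_\omega(\Psi_0)=\sum_j\gamma_j(\omega)Z_j^\vee(\Psi_0,\omega)\qquad\text{if }\operatorname{supp}\Psi_0\subset\Omega^\vee(F).\tag{4.6}$$
For fixed $\eta$, take for $\Psi_0$ the characteristic function of a small neighbourhood of a point of $O_j$. Then $Z_j^\vee(\Psi_0,\omega)$ is a nonzero monomial in the $q_i^{-s_i}$, and the other terms vanish. So $\gamma_j$ is rational and has the stated regularity.

Finally let $\Psi$ be arbitrary. It is fixed by a compact open subgroup of $G(F)$. So the $m_j\Psi$ are invariant under a compact open subgroup of $T$, and the $Z_j^\vee(\Psi,\omega)$ vanish for all but finitely many $\eta$.

Choose $e\ge1$ with $T^e\subset\chi(G(F))$. A common denominator of the $Z_j^\vee(\Psi,\omega)$ divides a nonzero Laurent polynomial $R(\omega)$ in the $q_i^{-es_i}$. We may write $R(\omega)=\sum_gc_g\,\omega(\chi(g))$ as a finite sum over $G(F)$. Put $\Psi_1=\sum_gc_g\,g\Psi$.

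By (4.4), the $Z_j^\vee(\Psi_1,\omega)$ are Laurent polynomials. By Mellin inversion, all $m_j\Psi_1$ are supported in some compact open set $T_0\subset T$. The function $\Psi_0=(\mathbf 1_{T_0}\circ P^\vee)\,\Psi_1$ is supported in $\Omega^\vee(F)$, and $m_j\Psi_0=m_j\Psi_1$ for all $j$. Using (4.4), (4.5) and (4.6), we obtain
$$R(\omega)L_\omega(\Psi)=L_\omega(\Psi_1)=L_\omega(\Psi_0)=R(\omega)\sum_j\gamma_j(\omega)Z_j^\vee(\Psi,\omega).$$
Dividing by $R(\omega)$ completes the proof. ∎

**Corollary 4.4.** *Let $f\in F[V]$ be a relative invariant divisible by every $P_i$. There are rational functions $\gamma_j$ of the quasi-character $\omega$ of $F^\times$ such that*
$$\int_{V(F)}\widehat\Psi\,\omega(f)\,dx=\sum_j\gamma_j(\omega)\int_{O_j}\Psi\,\omega(f^\vee)^{-1}dy .$$
*In particular, if $r=1$, this holds for every nonconstant relatively invariant polynomial over $F$.*

*Proof.* Up to a constant, $f=\prod_i(N_{F_i/F}P_i)^{a_i}$ with all $a_i>0$. Each component of the family $\prod_i\omega^{a_i}\circ N_{F_i/F}$ meets the region where all $\operatorname{Re}s_i>0$. It also meets the region where all $\operatorname{Re}s_i\ll0$. So it lies in the polar set of none of the functions in Theorem 4.3, and we may restrict the identity to it. ∎

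**Remark 4.5.** We make no claim for a single relative invariant which omits some of the $P_i$. The corresponding family may lie in the polar set of the $Z_j^\vee$. We also do not treat the restrictions of $\omega(P)$ to individual orbits in $V(F)$, and we do not compute the $\gamma_j$.

**Example 4.6.** Let $m\ge2$, and let $G=Sp_{2m}\times SO_3\times GL_1$ act on the space $V$ of $2m\times3$ matrices. This prehomogeneous vector space is not regular (see [SK77]). Its basic relative invariant is $P(x)=\operatorname{tr}\big(({}^t\!xJx)^2\big)$, where $J$ defines the symplectic form. The orbit $O^\vee$ consists of the matrices of rank two in $\Omega^\vee$, and it has codimension $2m-2$.

For every $\omega$, the distribution $\omega(P^\vee)^{-1}|P^\vee|^{-3m/2}d\xi$ on $\Omega^\vee(F)$ has the equivariance (4.4) and has full support. So equivariance alone cannot determine the support of the Fourier transform of $\omega(P)$. Theorem 4.3 shows that this distribution does not occur.

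**Example 4.7.** Take the castling transform of Example 4.6, namely the action of $Sp_{2m}\times SO_3\times GL_{6m-1}$ on $V^\vee\otimes F^{6m-1}$. It is irreducible and not regular, and it has $r=1$. It has infinitely many orbits, because $Sp_{2m}\times SO_3$ has dimension $2m^2+m+3$, while the Grassmannian of $3m$-planes in $V^\vee$ has dimension $9m^2$. Both classical hypotheses fail for this space, and Corollary 4.4 gives its functional equation over every $p$-adic field.
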